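\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{corA}{Corollary A}
\newtheorem*{corB}{Corollary B}
\newtheorem*{corC}{Corollary C}
\newtheorem*{corD}{Corollary D}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand\bR{\mathbb{R}}
\newcommand\bZ{\mathbb{Z}}
\newcommand\bQ{\mathbb{Q}}
\newcommand\rpd{\mathbb{RP}^d}
\newcommand\SL{\mathrm{SL}}
\newcommand\cW{\mathcal{W}}
\newcommand\cS{\mathcal{S}}
\newcommand\eps{\epsilon}
\newcommand\vpi{\varphi}
\newcommand\ovl{\overline}
\newcommand\pr{\operatorname{pr}}

\begin{document}

\title[Convex projective manifolds and hyperbolic pieces]
{An obstruction to convex $\rpd$-structures on manifolds glued from
hyperbolic pieces}
\author{Claude}
\date{Autonomous unpublished manuscript}

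\begin{abstract}
Benoist proved that a closed $3$-manifold with an indecomposable convex
projective structure decomposes into hyperbolic pieces. We show that
the converse is false, and that it fails for almost every way of gluing
any given pieces. In every dimension $d\geq 3$, each cusp of a
hyperbolic piece has a finite set of slopes, and a gluing can be convex
projective only if it matches a slope of one set with a slope of the
other. The main tool is a collar inequality for flat hypersurfaces
whose constant is universal.
\end{abstract}
\maketitle

\section*{Introduction}

An open subset of $\rpd$ is {\em properly convex} if it is a bounded
convex subset of an affine patch. A {\em convex projective manifold} is
the quotient of such a set by a discrete torsion-free group of
collineations. Hyperbolic manifolds are examples, by the Klein model.
A basic problem is to decide which closed manifolds are convex
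projective (see the survey \cite{CLM}).

In dimension two the problem is solved by cutting and pasting. Choi and
Goldman \cite{CG} decompose a $2$-orbifold of negative Euler
characteristic into elementary pieces, and show that the deformation
space of each piece fibers over the whole space of boundary invariants.
Any two boundary curves can therefore be made to match, and every
topological pasting is realized geometrically.

In dimension three there is again a decomposition. Suppose that a closed
convex projective $3$-manifold is {\em indecomposable}, which means that
the cone over its universal cover is not a product of smaller cones.
Benoist \cite{Ben} proved that totally geodesic tori and Klein bottles
cut it into atoroidal pieces. Thus all pieces of its geometric
decomposition are hyperbolic. He also constructed examples with a
nontrivial decomposition. Ballas, Danciger and Lee \cite{BDL} raised the
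question of a converse: is every closed $3$-manifold glued from
hyperbolic pieces convex projective? They proved that the doubles of
many cusped hyperbolic $3$-manifolds are. We show that the answer is no.

Let $d\geq3$. A {\em hyperbolic piece} is a compact connected oriented
$d$-manifold whose boundary is a nonempty union of tori and whose
interior has a complete hyperbolic metric of finite volume. A closed
connected manifold is {\em glued from hyperbolic pieces} if it is
obtained from finitely many of them by identifying the boundary tori in
pairs by orientation-reversing diffeomorphisms. A {\em slope} on a torus
$T$ is a line in $H^1(T;\bQ)$. When $d=3$, this is the same as an
isotopy class of essential simple closed curves.

\begin{thmA}
To each boundary torus $T$ of a hyperbolic piece $N$ one can assign a
finite set $\cS(N,T)$ of slopes with the following property. Let $M$ be
glued from hyperbolic pieces, and suppose that $M$ is homotopy
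equivalent to a closed convex projective manifold. Then each gluing map
\[\partial N\supset T\longrightarrow T'\subset\partial N'\]
carries some slope of $\cS(N,T)$ to a slope of $\cS(N',T')$.
\end{thmA}

The set $\cS(N,T)$ does not depend on the other pieces or on the gluing
maps. Hence one bad gluing map rules out a convex structure, whatever
the rest of the manifold may be. The statement resembles Hatcher's
finiteness theorem for boundary slopes \cite{Hat}, although no
surface is produced.

Behind Theorem A is an inequality whose constant depends only on the
dimension. A function $\psi$ on a group is a {\em quasimorphism} if its
{\em defect} $\sup|\psi(gh)-\psi(g)-\psi(h)|$ is finite, and it is
{\em homogeneous} if $\psi(g^n)=n\psi(g)$ for all $g$ and $n$. A subgroup
$A$ is {\em malnormal} if $gAg^{-1}\cap A$ is trivial for all $g\notin A$.
The group of a torus between hyperbolic pieces is malnormal.

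\begin{thmB}
For each $d\geq 3$ there is a constant $C_d$ with the following
property. Let $M$ be a closed orientable convex projective $d$-manifold,
and let $A\cong\bZ^{d-1}$ be a malnormal subgroup of $\pi_1(M)$. Then
some surjective homomorphism $A\to\bZ$ extends to a homogeneous
quasimorphism on $\pi_1(M)$ of defect at most $C_d$. One can take
$C_3=5\cdot10^4$.
\end{thmB}

We state four consequences.

\begin{corA}
Let $M$ be glued from hyperbolic pieces, and let $T$ be one of the
gluing tori. Let $h$ be an orientation-preserving diffeomorphism of $T$
none of whose eigenvalues on $H^1(T;\bR)$ is a root of unity. Form $M_n$
by composing the gluing map at $T$ with $h^n$, and fix $m\geq1$. Then for
all but finitely many $n$, no cover of $M_n$ of degree at most $m$ is
convex projective.

In particular, in every dimension $d\geq3$ there are closed manifolds
glued from hyperbolic pieces that are not convex projective.
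\end{corA}

\begin{corB}
Let $d=3$, and fix boundary tori $T$ and $T'$ of hyperbolic pieces. Up to
isotopy, the gluing maps $T\to T'$ that occur in convex projective
manifolds lie in finitely many families $\{f\circ t^k: k\in\bZ\}$, where
$t$ is a Dehn twist. Thus $O(R)$ of the gluing matrices with entries of
size at most $R$ occur, out of a total of order $R^2$.
\end{corB}

In the next two statements, $N_1$ and $N_2$ are exteriors of hyperbolic
knots in $S^3$, with meridians $\mu_i$ and longitudes $\lambda_i$.

\begin{corC}
Glue $N_1$ to $N_2$ by identifying $\mu_1+a\lambda_1$ with $\lambda_2$,
and $\lambda_1$ with $\mu_2+b\lambda_2$. If $|a|$ and $|b|$ are large,
then the resulting integral homology sphere is not convex projective.
\end{corC}

\begin{corD}
Let both knots be the figure-eight knot. No gluing that identifies
$\lambda_2$ with $(10^{10}+1)\mu_1+10^5\lambda_1$ gives a convex
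projective manifold.
\end{corD}

We know of no earlier example of a closed manifold glued from hyperbolic
pieces that is not convex projective. In dimension three, all such
manifolds have metrics of nonpositive curvature by Leeb \cite{Leeb}, so
the obstruction is specific to projective geometry. The restrictions in
\cite{Ben}, and those of Riolo, Seppi and Slavich \cite{RSS} in higher
dimensions, concern the types of geometry that can appear. For
reflection orbifolds built on truncation polytopes, existence was
studied by Marquis \cite{Mar} and by Choi, Lee and Marquis \cite{CLM2};
in that setting two pieces can be glued in only finitely many ways.

Two questions remain open here. We do not decide whether a family in
Corollary B can contain infinitely many convex projective gluings, nor
whether every manifold glued from hyperbolic pieces has some convex
projective finite cover. We have not tried to optimize the constants.

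The idea of the proof is as follows. The group of a gluing torus
preserves a simplex of codimension one, which we call a wall. Its
eigenvalues determine a convex body in $H_1(T;\bR)$ whose interior misses
a translate of the lattice. By the flatness theorem of the geometry of
numbers, some integral class $\vpi$ has bounded width on this body. The
class is the same for the two sides of $T$. We use $\vpi$ to measure the
angle that two walls subtend at a third. A collar inequality shows that
at most one of the three angles formed by three walls is large. It
follows that $\vpi$ is bounded in terms of either adjacent piece alone.

Several ingredients are borrowed. The statement about three angles is an
inequality of the type introduced by Behrstock \cite{Beh} and
axiomatized by Bestvina, Bromberg and Fujiwara \cite{BBF}. The rounding
procedure of \S\ref{subsec:round} is a version of one in \cite{BBFS}.
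The construction of quasimorphisms follows the pattern of Hull and Osin
\cite{HO}, and uniform bounds of this kind in hyperbolic geometry are
due to Calegari \cite{CalL}. One case of the collar inequality uses the
iteration in Shimizu's lemma \cite{Shi}. What is new is that a suitable
integral class satisfies these inequalities with constants independent
of the convex domain and of the group.

\S\ref{sec:walls} contains the linear algebra of walls.

\S\ref{sec:slope} defines the slope of a wall.

\S\ref{sec:collar} proves the collar inequality.

\S\ref{sec:angles} defines the angles and shows that, after truncation,
they form a cocycle up to a uniformly bounded error.

\S\ref{sec:proofs} proves Theorems A and B and the corollaries.

\section{Preliminaries on walls}\label{sec:walls}

We define walls and introduce coordinates adapted to them. The structure
described in this section is essentially known, from Benoist \cite{Ben}
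for $d=3$ and from Bobb \cite{Bobb} in general. Malnormality permits
short proofs, which we include.

Throughout \S\S\ref{sec:walls}--\ref{sec:angles}, $M$ is a closed
orientable convex projective $d$-manifold with $d\geq3$. Its universal
cover is the space of rays of an open convex cone
$\Omega\subset\bR^{d+1}$ whose closure contains no line. We identify
$\Gamma=\pi_1(M)$ with a subgroup of $\SL(d+1,\bR)$ preserving $\Omega$.
It acts properly and cocompactly on the space of rays, and preserves the
Hilbert metric.

We fix finitely many subgroups $A_j\cong\bZ^{d-1}$ of $\Gamma$ forming a
{\em malnormal collection}. This means that $gA_ig^{-1}\cap A_j$ is
trivial unless $i=j$ and $g\in A_i$.

\subsection{Definition of walls}

We use the flat torus theorem of Islam and Zimmer \cite{IZ}. It says
that a maximal abelian subgroup of $\Gamma$ acts cocompactly on a
properly embedded open simplex, fixing each vertex, and that the
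dimension of the simplex is the rank of the subgroup.

A nontrivial malnormal abelian subgroup is maximal abelian. Thus $A_j$
preserves a simplicial cone $Y_j$ which is the intersection of $\Omega$
with a hyperplane. For each coset $gA_j$, we call $Y=gY_j$ a {\em wall}
and put $A_Y=gA_jg^{-1}$. Let $\cW$ be the set of walls. Since $\Gamma$
preserves orientation, $A_Y$ preserves each of the two {\em sides} of
$Y$, that is, the components of $\Omega-Y$.

\begin{lem}\label{lem:walls}
\begin{itemize}
\item[(i)] The closures of the walls of two distinct cosets meet only at
$0$. The stabilizer of $Y$ is $A_Y$, and the walls form a locally finite
family in $\Omega$.
\item[(ii)] Each side of a wall contains another wall.
\item[(iii)] If $X\neq Y$ and $1\neq\gamma\in A_Y$, then neither of the
walls $X$ and $\gamma X$ separates the other from $Y$. Hence their sides
not containing $Y$ are disjoint.
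\end{itemize}
\end{lem}
\begin{proof}
(i) Suppose that $\ovl Y\cap\ovl{Y'}\neq\{0\}$. Since $d\geq3$, the
intersection contains a nonzero point of $\partial\Omega$. Straight rays
toward this point in the two simplices stay at bounded Hilbert distance.
By cocompactness and properness, there are unbounded sequences
$\gamma_n\in A_Y$ and $\gamma_n'\in A_{Y'}$ for which
$\gamma_n^{-1}\gamma_n'$ takes finitely many values. Then
$\gamma_m\gamma_n^{-1}=\gamma_m'\gamma_n'^{-1}\neq1$ for some $m$ and $n$.
By malnormality the two cosets are equal. This also identifies the
stabilizer. Local finiteness holds because there are finitely many
orbits of walls and $A_Y$ is cocompact on the rays of $Y$.

(ii) By (i), the walls project to disjoint embedded tori in $M$. A side
of $Y$ containing no wall would give a compact piece of $M$ whose
boundary is a single torus, included by a homotopy equivalence. This is
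impossible, since the fundamental class of the boundary vanishes in the
piece.

(iii) The walls $\gamma^nX$ are distinct by malnormality. If $\gamma X$
separated $X$ from $Y$, so would every $\gamma^nX$ with $n\geq1$,
contrary to local finiteness. The other case follows on replacing $X$ and
$\gamma$ by $\gamma X$ and $\gamma^{-1}$.
\end{proof}

\subsection{Coordinates of a wall}

Fix a wall $Y$. Let $e_1,\dots,e_d$ span the edges of $\ovl Y$, and let
$\ell$ be a nonzero linear form vanishing on $Y$. Whenever we work in the
coordinates of $Y$, {\em we multiply each $\gamma\in A_Y$ by the positive
scalar that makes $\ell\circ\gamma=\ell$}. Then
$\gamma e_k=\exp(\gamma_k)e_k$ for real numbers $\gamma_k$.

The action on the simplex is proper and cocompact. So
$\gamma\mapsto(\gamma_1,\dots,\gamma_d)$ identifies $A_Y$ with a lattice
in a hyperplane transverse to $(1,\dots,1)$:
\[H=\Big\{u\in\bR^d:\sum a_ku_k=0\Big\},\qquad \sum a_k=1.\]

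For a wall $X\neq Y$, we write $\ell_X$ for a linear form that vanishes
on $X$ and is positive on $Y$. By Lemma \ref{lem:walls},
$\ell_X(e_k)>0$ for all $k$, and $\ell_X$ is positive on $\gamma X$ for
$1\neq\gamma\in A_Y$.

\begin{lem}\label{lem:coords}
There are linear forms $x_1,\dots,x_d$ with $x_j(e_k)=\delta_{jk}$ and
$x_k\circ\gamma=\exp(\gamma_k)x_k$ for $\gamma\in A_Y$, which are
positive on $\ovl\Omega-\ovl Y$. All $a_k$ are positive, and there is a
constant $c$ such that
\begin{equation}\label{eqn:height}
|\ell|\leq c\prod x_k^{a_k}\quad\hbox{on }\ovl\Omega.
\end{equation}
\end{lem}
\begin{proof}
Fix $j$, and consider the forms $\xi$ that are nonnegative on $\Omega$
and satisfy $\xi(e_k)=\delta_{jk}$. There is one, because a supporting
form at $\sum_{k\neq j}e_k$ is not a multiple of $\ell$. Since $\ell$
takes both signs on $\Omega$, these forms fill a compact segment,
possibly a point. The maps $\xi\mapsto\exp(-\gamma_j)\,\xi\circ\gamma$
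preserve the segment and so fix its midpoint, which we call $x_j$. It is
positive on $\Omega$.

Let $q$ be the vector with $x_k(q)=0$ for all $k$ and $\ell(q)=-1$. Every
linear form $\xi$ can be written as
\begin{equation}\label{eqn:plus}
\xi=\xi^+-\xi(q)\,\ell,\qquad\hbox{where }\ \xi^+=\sum_k\xi(e_k)\,x_k.
\end{equation}
Choose a wall $X$ on the side where $\ell>0$, and a point $z\in X$.

Suppose that some $a_j\leq0$. Then $H$ contains a nonzero vector $u$ with
all $u_k\leq0$. By Dirichlet's approximation theorem there are lattice
points $\gamma=tu+o(1)$ with $t\to\infty$. For these,
\[\ell_X(\gamma z)=\ell_X(\gamma z)-\ell_X(z)
=\sum_k\ell_X(e_k)\,x_k(z)\,(\exp(\gamma_k)-1)\]
is eventually negative, which is a contradiction. So all $a_k>0$.

Evaluating \eqref{eqn:plus} for $\xi=\ell_X$ at $z$ shows that
$\ell_X(q)>0$. Fix $1\neq\gamma_0\in A_Y$, and let $y\in\Omega$. After
applying an element of $A_Y$ and a positive scalar, we may assume that
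$\prod x_k(y)^{a_k}=1$ and that $(x_k(y))_k$ lies in a fixed compact set.
By Lemma \ref{lem:walls}(iii), one of $\ell_X(y)$ and $\ell_X(\gamma_0y)$
is nonnegative. Hence
\[\ell_X(q)\,\ell(y)\leq\max\{\ell_X^+(y),\ell_X^+(\gamma_0y)\},\]
and the right side is bounded. A wall on the other side of $Y$ bounds
$-\ell(y)$ in the same way. This proves \eqref{eqn:height}. In
particular, a point of $\ovl\Omega$ at which some $x_k$ vanishes has
$\ell=0$, and so lies in $\ovl Y$.
\end{proof}

We call $q$ the {\em pole} of $Y$. Its sign and scale are determined by
the choice of $\ell$.

\subsection{Pairs of walls}

Let $Y\neq Y'$ be walls, and use primes for the data of $Y'$. We always
choose $\ell$ positive on $Y'$, and $\ell'$ positive on $Y$. The number
\[D=D(Y,Y')=\ell'(q)\,\ell(q')\]
is independent of the remaining choices. For two disjoint hyperplanes in
hyperbolic space, the same expression is the square of the hyperbolic
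cosine of their distance.

\begin{lem}\label{lem:positive}
The numbers $x_i'(e_k)$, $x_i'(q)$, $\ell'(e_k)$ and $\ell'(q)$ are
positive, as are those obtained by exchanging $Y$ and $Y'$. In the
coordinates of $Y$,
\begin{equation}\label{eqn:four}
\begin{aligned}
\ell'^+(q')&=D-1, &\qquad x_i'^+(q')&=x_i'(q)\,\ell(q'),\\
\ell'^+(e_i')&=\ell'(q)\,\ell(e_i'), &\qquad
x_i'^+(e_i')&=1+x_i'(q)\,\ell(e_i').
\end{aligned}
\end{equation}
In particular, $D>1$.
\end{lem}
\begin{proof}
Let $\xi$ be $x_i'$ or $\ell'$. We already know that $\xi(e_k)>0$. The
form $\xi$ vanishes at $e_j'$ for $j\neq i$, where $\xi^+$ and $\ell$ are
positive. So $\xi(q)>0$ by \eqref{eqn:plus}. The four identities are
instances of \eqref{eqn:plus}, and $\ell'^+(q')$ is a sum of positive
terms.
\end{proof}

\section{The slope of a wall}\label{sec:slope}

This section attaches to each wall a positive number $\eps$ and an
integral class $\vpi$. Both are defined from the eigenvalues of $A_Y$
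alone. We then show that they control the position of every other wall.

\subsection{The flatness theorem}

The {\em width} of a linear form on a compact set is the difference
between its maximum and its minimum. Khinchin's flatness theorem (see
\cite{KL}) gives a constant $\omega$, depending only on $d$, with the
following property. If the interior of a convex body in $\bR^{d-1}$
contains no point of $\bZ^{d-1}$, then some nonzero integral linear form
has width at most $\omega$ on the body. For $d=3$ one can take
$\omega=1+2/\sqrt3$, by Hurkens \cite{Hur}.

For a wall $Y$ and $u\in H$, put
\[E(u)=\log\sum_k a_k\exp(u_k).\]
Since all $a_k>0$, the function $E$ is convex and proper on $H$, and it
is positive except that $E(0)=0$. Define
\[\eps=\eps_Y=\max_{u\in H}\ \min_{\gamma\in A_Y}E(u+\gamma)>0,
\qquad B=\{u\in H:E(u)\leq\eps\}.\]
The lattice translates of $B$ cover $H$. The interior of $B$ misses the
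coset $u+A_Y$ of any $u$ that attains the maximum.

\begin{defn}
For each wall $Y$, choose a surjective homomorphism
$\vpi_Y:A_Y\to\bZ$ whose linear extension to $H$ has width at most
$\omega$ on $B$. We make one choice in each $\Gamma$-orbit of walls and
transport it by conjugation.
\end{defn}

For $L\geq1$, convexity gives $\{E\leq L\eps\}\subset LB$. Therefore
\begin{equation}\label{eqn:width}
\vpi_Y\hbox{ has width at most }L\omega\hbox{ on }\{E\leq L\eps\}.
\end{equation}

\subsection{Minimal pairs}

A pair $(\xi,z)$ consisting of a linear form and a vector is
{\em positive} for $Y$ if $\xi(e_k)>0$ and $x_k(z)>0$ for all $k$. Its
{\em shares} are the numbers
\[s_k=\frac{\xi(e_k)\,x_k(z)}{\xi^+(z)},\]
whose sum is $1$. Let $\pr:\bR^d\to H$ be the projection along
$(1,\dots,1)$, and put
\[v=v(\xi,z)=\pr\big((\log(s_k/a_k))_k\big).\]
Then $s_k=a_k\exp(v_k-E(v))$. For $\gamma\in A_Y$, it follows that
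\begin{equation}\label{eqn:move}
\xi^+(\gamma z)=\xi^+(z)\exp\big(E(v+\gamma)-E(v)\big).
\end{equation}
A positive pair is {\em minimal} if $\xi(\gamma z)\geq\xi(z)$ for all
$\gamma\in A_Y$.

\begin{lem}\label{lem:minimal}
A minimal pair satisfies $v(\xi,z)\in B$ and
\[\sum_k(\sqrt{s_k}-\sqrt{a_k})^2\leq\eps.\]
\end{lem}
\begin{proof}
Since $\ell$ is invariant, minimality says that
$\xi^+(\gamma z)\geq\xi^+(z)$. By \eqref{eqn:move}, $v$ minimizes $E$ in
its coset, so $E(v)\leq\eps$. Using $\log t\geq2(1-t^{-1/2})$, we obtain
\[E(v)=\sum a_k\log\frac{a_k}{s_k}\geq2-2\sum\sqrt{a_ks_k}
=\sum(\sqrt{s_k}-\sqrt{a_k})^2.\qedhere\]
\end{proof}

\begin{lem}\label{lem:examples}
Let $Y'\neq Y$. The following pairs are minimal for $Y$:
\begin{itemize}
\item[(i)] $(\ell',z)$, where $0\neq z\in\ovl\Omega$ and $\ell'(z)\leq0$;
\item[(ii)] $(\ell',q')$ and $(x_i',q')$;
\item[(iii)] $(\xi,z)$, where $z\in\ovl\Omega-\ovl Y$, and $\xi\neq0$ is
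nonnegative on $\Omega$ and vanishes at $z$.
\end{itemize}
\end{lem}
\begin{proof}
The pairs in (i) and (ii) are positive by Lemmas \ref{lem:coords} and
\ref{lem:positive}. Let $1\neq\gamma\in A_Y$. In (i), we have
$\ell'(\gamma z)\geq0$ by Lemma \ref{lem:walls}(iii).

By the same lemma, $\ell'$ is positive on $\gamma Y'$ and
$\ell'\circ\gamma^{-1}$ is positive on $Y'$. So Lemma \ref{lem:positive}
applies to the walls $Y'$ and $\gamma Y'$ with the poles $q'$ and
$\gamma q'$. It gives $\ell'(\gamma q')>0$ and $x_i'(\gamma q')>0$, which
proves (ii). We record for later use that
\begin{equation}\label{eqn:newD}
D(Y',\gamma Y')=\ell'(\gamma q')\,\ell'(\gamma^{-1}q').
\end{equation}

In (iii), only $\xi(e_j)>0$ needs proof. All $\xi(e_k)$ are nonnegative,
and they are not all zero because $\xi$ is not a multiple of $\ell$.
Since $a_j>0$, some $\gamma\in A_Y$ has $\gamma_k<0$ for all $k\neq j$. If
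$\xi(e_j)=0$, then $\xi(\gamma z)<\xi(z)=0$, which is impossible.
\end{proof}

\section{A collar inequality}\label{sec:collar}

We prove that walls with small $\eps$ are far apart. Small $\eps$ does
not force any element of $A_Y$ to have eigenvalues near $1$, because some
$a_k$ may be much smaller than $\eps$. For this reason the Margulis lemma
is not enough, and we treat two cases by different methods.

\begin{thm}\label{thm:collar}
For distinct walls $Y$ and $Y'$,
\[\frac1{D(Y,Y')}\leq10^4\,\eps_Y\,\eps_{Y'}.\]
\end{thm}

We write $\eps=\eps_Y$ and $\eps'=\eps_{Y'}$. A wall is {\em round} if
$a_k\geq100\eps$ for all $k$.

\subsection{One of the walls is not round}

By symmetry, assume that $Y'$ is not round. Fix an index $i$. In the
coordinates of $Y$, let $r_k$, $s_k$ and $t_k$ be the shares of the
minimal pairs $(\ell',q')$, $(x_i',q')$ and $(\ell',e_i')$. By
\eqref{eqn:four},
\[r_k=\frac{\ell'(e_k)\,x_k(q')}{D-1},\quad
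s_k=\frac{x_i'(e_k)\,x_k(q')}{x_i'(q)\,\ell(q')},\quad
t_k=\frac{\ell'(e_k)\,x_k(e_i')}{\ell'(q)\,\ell(e_i')}.\]
In the coordinates of $Y'$, let $\rho$ and $\sigma_k$ be the $i$-th shares
of the minimal pairs $(\ell,q)$ and $(x_k,q)$:
\[\rho=\frac{\ell(e_i')\,x_i'(q)}{D-1},\qquad
\sigma_k=\frac{x_k(e_i')\,x_i'(q)}{x_k(q')\,\ell'(q)}.\]
These formulas give $\sigma_k/\rho=t_k/r_k$, and hence
$\sum r_k\sigma_k=\rho$. They also give
\[\sum_k s_k\sigma_k=\frac{x_i'^+(e_i')}{D}=\frac{1+(D-1)\rho}{D}.\]
Since $\sum r_k=\sum s_k=1$, we arrive at the identity
\begin{equation}\label{eqn:identity}
\frac{1-\rho}{D}=\sum_k(s_k-r_k)(\sigma_k-\rho).
\end{equation}

Let $m_i=\max\{\rho,\sigma_1,\dots,\sigma_d\}\leq1$, and put
\[\alpha_k=|\sqrt{s_k}-\sqrt{r_k}|,\qquad
\beta_k=|\sqrt{t_k}-\sqrt{r_k}|.\]
Then $|s_k-r_k|\leq\alpha_k^2+2\alpha_k\sqrt{r_k}$. Using
$\sigma_k/\rho=t_k/r_k$ again,
\[|\sigma_k-\rho|\leq m_i\,\frac{|t_k-r_k|}{\max\{t_k,r_k\}}
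\leq m_i\min\Big\{1,\frac{2\beta_k}{\sqrt{r_k}}\Big\}.\]
By Lemma \ref{lem:minimal} and the triangle inequality, $\sum\alpha_k^2$
and $\sum\beta_k^2$ are at most $4\eps$. So \eqref{eqn:identity} yields
\begin{equation}\label{eqn:twenty}
\frac{1-\rho}{D}\leq m_i\sum_k(\alpha_k^2+4\alpha_k\beta_k)
\leq20\,m_i\,\eps.
\end{equation}

It remains to choose $i$. If $\eps'\leq1/242$, choose it so that
$a_i'<100\eps'$. Lemma \ref{lem:minimal} for $Y'$ gives
\[\rho\leq m_i\leq\big(\sqrt{a_i'}+\sqrt{\eps'}\big)^2
\leq121\eps'\leq1/2.\]
Hence $1/D\leq4840\,\eps\eps'$. If $\eps'>1/242$, choose $i$ so that
$\rho\leq1/2$, which is possible because shares sum to $1$. Then
$1/D\leq40\eps<9680\,\eps\eps'$. This proves the theorem in the first
case.

\subsection{Both walls are round}

Now $\eps\leq1/300$. Put $p(t)=\exp(t)-1-t$. For $u\in H$ we have
\[\exp E(u)-1=\sum a_k\,p(u_k).\]
If $u\in B$, this is at most $1.01\eps$. Roundness then gives
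$p(u_k)\leq0.0101$, and so $|u_k|\leq1/6$. We also have
\[0.4\,t^2\leq p(t)\leq0.6\,t^2\quad\hbox{for }|t|\leq1/2.\]
Hence $\sum a_ku_k^2\leq2.53\eps$ on $B$. A point $u$ of $B+B-B$ therefore
has $|u_k|\leq1/2$ and $\sum a_ku_k^2\leq9\cdot2.53\eps$, so that
\begin{equation}\label{eqn:fourteen}
\exp E(u)\leq1+14\eps\quad\hbox{for }u\in B+B-B.
\end{equation}

The lattice translates of $B$ cover the connected space $H$, so there is
a nontrivial $\gamma\in A_Y$ in $B-B$. The point $v=v(\ell',q')$ lies in
$B$. By \eqref{eqn:plus}, \eqref{eqn:four}, \eqref{eqn:move} and
\eqref{eqn:fourteen},
\[0<\ell'(\gamma^{\pm1}q')
=(D-1)\exp\big(E(v\pm\gamma)-E(v)\big)-D\leq14\eps D.\]
Put $J(Y,Y')=196\,\eps_Y\eps_{Y'}D(Y,Y')$. By \eqref{eqn:newD},
\[J(Y',\gamma Y')\leq J(Y,Y')^2.\]
The walls $Y'$ and $\gamma Y'$ are again distinct and round, so the step
can be repeated. If $J(Y,Y')<1$, we obtain pairs of distinct translates
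of $Y'$ on which $J$ tends to $0$. But $J>196\eps'^2$ on all such pairs,
because $D>1$. Thus $J(Y,Y')\geq1$, which completes the proof of Theorem
\ref{thm:collar}. \qed

\section{Angles between walls}\label{sec:angles}

We define the angle that two walls subtend at a third, and prove its two
geometric properties. The rest of the section is combinatorial and uses
only these properties.

\subsection{Definition of angles}

For walls $X,Z\neq Y$, define, in the coordinates of $Y$,
\[f_Y(X)=-\vpi_Y\Big(\pr\big((\log\ell_X(e_k))_k\big)\Big),\qquad
\angle_Y(X,Z)=|f_Y(Z)-f_Y(X)|.\]
Rescaling the $e_k$ changes $f_Y$ by an additive constant. So the
differences $f_Y(Z)-f_Y(X)$ are well defined, and they are unchanged when
an element of $\Gamma$ is applied to all three walls. We have
\begin{equation}\label{eqn:equiv}
f_Y(\gamma X)=f_Y(X)+\vpi_Y(\gamma)\quad\hbox{for }\gamma\in A_Y.
\end{equation}
For any $z\in\Omega$, we also have
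\begin{equation}\label{eqn:diff}
f_Y(Z)-f_Y(X)=\vpi_Y\big(v(\ell_X,z)-v(\ell_Z,z)\big).
\end{equation}
Taking $z\in Z$ and using Lemmas \ref{lem:minimal} and
\ref{lem:examples}(i), we find that
\begin{equation}\label{eqn:behind}
\angle_Y(X,Z)\leq\omega\quad\hbox{if $X$ separates $Z$ from $Y$.}
\end{equation}

\subsection{Large angles}

Put $\theta=102\,\omega$.

\begin{prop}\label{prop:three}
For distinct walls $X,Y,Z$, at most one of the angles $\angle_X(Y,Z)$,
$\angle_Y(X,Z)$ and $\angle_Z(X,Y)$ exceeds $\theta$.
\end{prop}
\begin{proof}
It suffices to show that one of the first two is at most $\theta$. If one
of the three walls separates the other two, this follows from
\eqref{eqn:behind}. Assume that none does.

The walls that separate $Z$ from both $X$ and $Y$ are nested and finite
in number. Let $W$ be the one farthest from $Z$, or let $W=Z$ if there is
none. Then no wall separates $W$ from both $X$ and $Y$. Take $\ell_X$
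positive on $Y$ and $\ell_Y$ positive on $X$, with poles $q_X$ and $q_Y$.
Let $z\in W$. Since $W$ is on the same side of $X$ and of $Y$ as $Z$ is,
the numbers
\[h_Y=\frac{\ell_X(z)}{\ell_X(q_Y)\,\ell_Y(z)},\qquad
h_X=\frac{\ell_Y(z)}{\ell_Y(q_X)\,\ell_X(z)}\]
are positive. By Theorem \ref{thm:collar},
\[h_Xh_Y=1/D(X,Y)\leq10^4\eps_X\eps_Y.\]
By symmetry we may assume that $h_Y\leq100\eps_Y$.

We work in the coordinates of $Y$. For all $\gamma\in A_Y$ we have
$\ell_X(\gamma z)\geq0$. Otherwise $\gamma\neq1$, and $\gamma^{-1}X$
separates $W$ from $Y$. By Lemma \ref{lem:walls}(iii), it then separates
$W$ from $X$ as well, contrary to the choice of $W$. So \eqref{eqn:plus}
gives
\[\ell_X^+(\gamma z)\geq\ell_X(q_Y)\,\ell_Y(z)
=\frac{\ell_X^+(z)}{1+h_Y}.\]
Let $v=v(\ell_X,z)$, and choose $\gamma$ with $E(v+\gamma)\leq\eps_Y$. By
\eqref{eqn:move},
\[E(v)\leq\eps_Y+\log(1+h_Y)\leq101\,\eps_Y.\]
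Since $v(\ell_W,z)\in B$, equations \eqref{eqn:width} and
\eqref{eqn:diff} give $\angle_Y(X,W)\leq101\omega$. Finally,
$\angle_Y(W,Z)\leq\omega$ by \eqref{eqn:behind}.
\end{proof}

\begin{prop}\label{prop:finite}
For any walls $X$ and $Z$, only finitely many walls $Y$ have
$\angle_Y(X,Z)>3\omega$.
\end{prop}
\begin{proof}
Otherwise there are a wall $Y$ and elements $g_n$ in distinct cosets
$A_Yg_n$ with $\angle_Y(g_nX,g_nZ)>3\omega$. We use the coordinates of
$Y$, and write $u(y)=\pr((\log x_k(y))_k)$.

Choose $z\in X$, $z'\in Z$ and $R>0$ so that $Rz-z'$ and $Rz'-z$ lie in
$\Omega$. Multiply $g_n$ on the left by an element of $A_Y$ and by a
positive scalar, so that $(x_k(g_nz))_k$ stays in a compact subset of the
open orthant. The same then holds for $z'$. By \eqref{eqn:height}, we may
assume that $g_nz\to y$ and $g_nz'\to y'$.

Since the action is proper, $y\in\partial\Omega$. A supporting form $\xi$
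at $y$ also vanishes at $y'$, because $Ry-y'\in\ovl\Omega$. Both limits
are boundary points at which all $x_k$ are positive, so neither is in
$\ovl Y$. By Lemma \ref{lem:examples}(iii), $v(\xi,y)$ and $v(\xi,y')$ lie
in $B$. Thus $|\vpi_Y(u(y)-u(y'))|\leq\omega$.

The points $v(\ell_{g_nX},g_nz)$ and $v(\ell_{g_nZ},g_nz')$ also lie in
$B$. Therefore
\[\angle_Y(g_nX,g_nZ)\leq\omega+|\vpi_Y(u(g_nz)-u(g_nz'))|
\leq2\omega+o(1),\]
which is a contradiction.
\end{proof}

\subsection{Rounding the angles}\label{subsec:round}

We are going to sum over many walls, so small errors must be made exactly
zero. As in \cite{BBFS}, this is done by a bounded change of the functions
$f_X$.

Fix a wall $X$. Form a graph with vertex set $\cW-\{X\}$ by joining $Y$ to
$Z$ whenever $\angle_Y(X,Z)>6\theta$ or $\angle_Z(X,Y)>6\theta$.

\begin{lem}\label{lem:component}
On each component of this graph, $f_X$ varies by at most $2\theta$.
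\end{lem}
\begin{proof}
Write $Y\prec Z$ if $\angle_Y(X,Z)>3\theta$. We first show that this
relation has no cycles. Given $Y_1\prec Y_2\prec\cdots$, we claim for
$n\geq2$ that $Y_n\neq Y_1$ and $\angle_{Y_n}(X,Y_1)\leq2\theta$. For $n=2$
this follows from Proposition \ref{prop:three}. If it holds for $n$, then
$\angle_{Y_n}(Y_1,Y_{n+1})>\theta$. So $Y_{n+1}\neq Y_1$ and
$\angle_{Y_{n+1}}(Y_1,Y_n)\leq\theta$. Since also
$\angle_{Y_{n+1}}(X,Y_n)\leq\theta$, the claim holds for $n+1$.

Call an element $R$ of a set $S$ of vertices a {\em root} if
$\angle_R(X,Z)>4\theta$ for all $Z\in S-\{R\}$. We show by induction on
$|S|$ that every finite connected $S$ has a root. Choose $W\in S$ with no
predecessor in $S$ under $\prec$. Let $S'$ be a component of $S-\{W\}$,
with root $R$. Since $\angle_R(X,W)\leq3\theta$, every $Z\in S'-\{R\}$ has
$\angle_R(W,Z)>\theta$, and so $\angle_W(R,Z)\leq\theta$. Thus $f_W$ varies
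by at most $2\theta$ on $S'$. Some $Z\in S'$ is joined to $W$, and by the
choice of $W$ this means that $\angle_W(X,Z)>6\theta$. Hence
$\angle_W(X,\cdot)>4\theta$ on $S'$. This holds for each $S'$, so $W$ is a
root of $S$.

Any two vertices of a component lie in a finite connected set. By
Proposition \ref{prop:three}, the values of $f_X$ on that set are within
$\theta$ of its value at the root.
\end{proof}

Let $F_X(Y)$ be the average of the supremum and the infimum of $f_X$ on
the component of $Y$. Then $|F_X-f_X|\leq\theta$. The differences of
values of $F_X$ are again $\Gamma$-invariant, and \eqref{eqn:equiv} holds
for $F$.

Put $\kappa=8\theta$. If $|F_Y(X)-F_Y(Z)|>\kappa$, then $Y$ and $Z$ are
joined in the graph of $X$. Thus
\begin{equation}\label{eqn:strong}
|F_Y(X)-F_Y(Z)|>\kappa\quad\hbox{implies}\quad F_X(Y)=F_X(Z).
\end{equation}

A {\em marked wall} is an ordered pair $o=(Z,Z')$ of distinct walls. Put
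$F_Y(o)=F_Y(Z)$ for $Y\neq Z$, and $F_Z(o)=F_Z(Z')$. Then
\eqref{eqn:strong} holds with $o$ in place of $Z$, for all $X\neq Y$.
Indeed, its hypothesis is false if $X=Z$, and its conclusion is true by
definition if $Y=Z$.

\subsection{An approximate cocycle}

Let $\tau$ be the odd function with $\tau(s)=\max\{s-2\kappa,0\}$ for
$s\geq0$. For marked walls, define
\begin{align*}
c_Y(o_1,o_2)&=\tau\big(F_Y(o_2)-F_Y(o_1)\big),\\
b_Y(o_1,o_2,o_3)&=c_Y(o_1,o_2)+c_Y(o_2,o_3)+c_Y(o_3,o_1).
\end{align*}

\begin{prop}\label{prop:cocycle}
We have $c_{gY}(go_1,go_2)=c_Y(o_1,o_2)$ for $g\in\Gamma$. For fixed $o_1$
and $o_2$, only finitely many $c_Y(o_1,o_2)$ are nonzero. For all
$o_1,o_2,o_3$,
\[\sum_{Y\in\cW}|b_Y(o_1,o_2,o_3)|\leq12\kappa<10^4\omega.\]
\end{prop}
\begin{proof}
The first statement is clear, and the second follows from Proposition
\ref{prop:finite}. For $s,t\geq0$ we have
$0\leq\tau(s+t)-\tau(s)-\tau(t)\leq2\kappa$. So $|b_Y|\leq2\kappa$, and it
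suffices to show that $b_Y\neq0$ for at most six walls.

If $b_Y\neq0$, then the three numbers $F_Y(o_i)$ are distinct, and two of
them differ by more than $2\kappa$. Let $P$ be the set of walls with
$|F_Y(o_1)-F_Y(o_2)|>2\kappa$. We show that at most two members of $P$
have $b_Y\neq0$; the other two pairs of indices are treated alike.

Let $Y\neq Y'$ be in $P$. For some $i\in\{1,2\}$ we have
$|F_{Y'}(Y)-F_{Y'}(o_i)|>\kappa$, so $F_Y(Y')=F_Y(o_i)$ by
\eqref{eqn:strong}. For the other index $j$, this gives
$|F_Y(Y')-F_Y(o_j)|>\kappa$, and so $F_{Y'}(Y)=F_{Y'}(o_j)$. After
exchanging the names of the two walls if necessary, we thus have
\[F_Y(Y')=F_Y(o_2),\qquad F_{Y'}(Y)=F_{Y'}(o_1).\]

Say that a wall $X\in P$ has {\em type} $i$ if
$|F_X(o_i)-F_X(o_3)|>\kappa$. Every member of $P$ has type $1$ or type $2$.
If $Y'$ has type $1$, then \eqref{eqn:strong} gives
$F_Y(o_3)=F_Y(Y')=F_Y(o_2)$, and $b_Y=0$. Similarly, if $Y$ has type $2$,
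then $b_{Y'}=0$. So each type contains at most one wall with $b\neq0$.
\end{proof}

\section{The proofs of Theorems A and B}\label{sec:proofs}

Theorem B follows by summing the functions $c_Y$ over all walls. For
Theorem A we use a single $c_Y$, regarded as a cochain on a cover of the
piece.

\subsection{Proof of Theorem B}

Take the collection consisting of $A$ alone, and let $X$ be the wall with
$A_X=A$. Choose a marked wall $o=(X,X')$, and put
\[\psi_0(g)=\sum_{Y\in\cW}c_Y(o,go).\]
By Proposition \ref{prop:cocycle}, $\psi_0$ is a quasimorphism of defect
at most $10^4\omega$. For $\gamma\in A$ we have $\gamma o=(X,\gamma X')$, so
only $Y=X$ contributes, and $\psi_0(\gamma)=\tau(\vpi_X(\gamma))$.

The homogenization $\psi(g)=\lim\psi_0(g^n)/n$ therefore restricts to
$\vpi_X$ on $A$. Homogenization at most doubles the defect (see Chapter 2
of \cite{Cal}). So we can take $C_d=2\cdot10^4\omega$, which is less than
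$5\cdot10^4$ when $d=3$. \qed

\subsection{Proof of Theorem A}

We first fix data depending only on $(N,T)$. Realize $N$ as the
complement of disjoint open cusp neighborhoods in a hyperbolic manifold.
Choose a smooth triangulation of $N$ with ordered vertices. Place the
universal cover $\tilde N$ in the upper half-space so that one boundary
component $\tilde T$ over $T$ is the horizontal plane at height $1$, with
$\tilde N$ below it. Let $A=\pi_1(T)$ be the stabilizer of $\tilde T$, and
put $N_T=\tilde N/A$.

Vertical projection induces a $1$-Lipschitz retraction $r:N_T\to T$. Let
$\eta$ be a closed $(d-2)$-form on $T$. Integrating $r^*\eta$ over
simplices gives a simplicial cocycle $\beta$ on $N_T$. It is bounded,
because the simplices are lifts of finitely many simplices of $N$. Its
restriction to $T$ represents $[\eta]$.

Now let $N$ be a piece of a manifold $M$ as in the theorem, and identify
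$\pi_1(M)$ with the group $\Gamma$ of the convex projective manifold. The
latter is orientable and has dimension $d$. The cusp subgroups of a
hyperbolic manifold form a malnormal collection. Hence no nontrivial
element of $\Gamma$ fixes two adjacent edges of the Bass--Serre tree of
the gluing, and so none fixes two distinct edges. That is, the groups of
the gluing tori form a malnormal collection, and
\S\S\ref{sec:walls}--\ref{sec:angles} apply to it.

The boundary components of $\tilde N$ correspond, equivariantly, to
distinct walls. Let $Y$ be the wall of $\tilde T$, so that $\vpi_Y$ is a
nonzero element of $H^1(T;\bZ)$. We claim that
\begin{equation}\label{eqn:goal}
|\langle\vpi_Y\cup[\eta],[T]\rangle|\leq C,
\end{equation}
where $C$ depends only on the data fixed above.

Assign a marked wall $o_p$ to each vertex $p$ of $\tilde N$, equivariantly
under $\pi_1(N)$. If $p$ lies on a boundary component, require the first
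entry of $o_p$ to be the wall of that component. This is possible because
the action on vertices is free. The $1$-cochain
\[\alpha(p,p')=c_Y(o_p,o_{p'})\]
is $A$-invariant, and so descends to $N_T$. It has four properties.
\begin{itemize}
\item[(a)] It has finite support in $N_T$.
\item[(b)] The $\ell^1$-norm of its coboundary $\delta\alpha$ is at most
$10^4\omega$ times the number of triangles of $N$.
\item[(c)] It vanishes on $\partial N_T-T$.
\item[(d)] On each edge of $T$, it is within $2\kappa$ of a cocycle
representing $\vpi_Y$.
\end{itemize}
To see (a) and (b), let $\tilde\sigma$ be a lift to $\tilde N$ of a simplex
of $N$. The lifts to $N_T$ are the images of $g\tilde\sigma$, as $Ag$ runs
over the cosets of $A$ in $\pi_1(N)$. The value of $c_Y$ or $b_Y$ on
$g\tilde\sigma$ is that of $c_{g^{-1}Y}$ or $b_{g^{-1}Y}$ on $\tilde\sigma$.
The walls $g^{-1}Y$ are distinct, so Proposition \ref{prop:cocycle} gives
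(a) and (b). Property (c) holds because $F_Y(o_p)$ is constant on each
boundary component other than $\tilde T$. In (d), the cocycle is
$F_Y(o_{p'})-F_Y(o_p)$, which represents $\vpi_Y$ by \eqref{eqn:equiv}.

Let $[N_T]$ be the locally finite fundamental chain. By (a), (c) and
Stokes' formula,
\[\langle\alpha\cup\beta,[T]\rangle
=\langle\delta\alpha\cup\beta,[N_T]\rangle.\]
Each triangle lies in a bounded number of $d$-simplices, and $\beta$ is
bounded. So (b) bounds the right side in terms of the fixed data.
Together with (d), this proves \eqref{eqn:goal}.

Let $[\eta]$ run over a basis of $H^{d-2}(T;\bR)$. By Poincar\'e duality,
only finitely many classes in $H^1(T;\bZ)$ satisfy the resulting
inequalities \eqref{eqn:goal}. Define $\cS(N,T)$ to be the set of slopes
spanned by the nonzero ones. This set depends only on the fixed data, and
it contains the slope of $\vpi_Y$.

Finally, suppose that $T$ is glued to $T'\subset\partial N'$. The two tori
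have the same image in $M$, so they determine the same $\Gamma$-orbit of
walls and the same class $\vpi_Y$. The slope of this class lies in both
$\cS(N,T)$ and $\cS(N',T')$. \qed

\subsection{Proofs of the corollaries}

\begin{proof}[Proof of Corollary A]
A connected cover of $M_n$ of degree at most $m$ is glued from covers of
degree at most $m$ of the pieces of $M$. There are finitely many of these,
independently of $n$. A finite covering of tori identifies their slopes.
So Theorem A gives two finite sets of slopes on $T$ such that, if one of
these covers is convex projective, then $h^n$ carries a slope of the first
set to a slope of the second.

No nonzero power of $h$ fixes a slope, since it would then have an
eigenvalue $\pm1$. Hence each pair of slopes is matched for at most one
$n$.

Hyperbolic pieces exist in every dimension; for example, the principal
congruence subgroup of level $3$ in $\mathrm{SO}^+(d,1;\bZ)$ gives one.
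Take $M$ to be its double. For $h$, take the linear map given by the
companion matrix of $x^{d-1}-x-1$, squared so as to have determinant $1$.
This polynomial has no root on the unit circle, since $|x|=|x+1|=1$
forces $x^3=1$, and then $x+1=-x^2$ is not a power of $x$.
\end{proof}

\begin{proof}[Proof of Corollary B]
Two orientation-reversing maps $T\to T'$ that send a given slope to the
same slope differ, up to isotopy and composition with $-1$, by a power of
the Dehn twist $t$ along that slope. So Theorem A gives finitely many
families. The norm of the matrix of $f\circ t^k$ grows linearly in $|k|$.
\end{proof}

\begin{proof}[Proof of Corollary C]
The gluing kills both meridians in homology, so the result is a homology
sphere. Let $t_i$ be the Dehn twist fixing $\lambda_i$ and sending $\mu_i$
to $\mu_i+\lambda_i$. Let $s$ send $\mu_1$ to $\lambda_2$ and $\lambda_1$
to $\mu_2$. The gluing map is $t_2^b\,s\,t_1^{-a}$.

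If the manifold is convex projective, then
$s\,t_1^{-a}(\nu_1)=t_2^{-b}(\nu_2)$ for slopes $\nu_1$ and $\nu_2$ in
fixed finite sets. As $|a|$ and $|b|$ tend to infinity, the left side
tends to $\mu_2$ in the projective line, and the right side tends to
$\lambda_2$. So equality fails when both are large.
\end{proof}

\begin{proof}[Proof of Corollary D]
The figure-eight knot has genus one, so $\lambda_1$ and $\lambda_2$ are
commutators. A homogeneous quasimorphism is invariant under conjugation,
and hence its absolute value on a commutator is at most its defect.

If the manifold were convex projective, Theorem B would give a nonzero
integral class $\vpi$ on the torus with $|\vpi(\lambda_i)|\leq5\cdot10^4$
for $i=1,2$. We have
\[\vpi(\lambda_2)=(10^{10}+1)\,\vpi(\mu_1)+10^5\,\vpi(\lambda_1).\]
If $\vpi(\mu_1)\neq0$, the right side exceeds $5\cdot10^9$ in absolute
value. If $\vpi(\mu_1)=0$, it is a nonzero multiple of $10^5$. Both cases
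are impossible.
\end{proof}

\end{document}
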